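\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Ga}{Ga}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

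\title[Multiplicity-free varieties with an arbitrary weight monoid]
{Multiplicity-free affine varieties\\ with an arbitrary weight monoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the multiplicity-free affine varieties of a connected reductive group that have a given weight monoid~$\Gamma$. This was known for saturated~$\Gamma$, that is, for normal varieties; we allow every finitely generated~$\Gamma$. The main step is an explicit formula, generalizing Weyl's character formula, that decomposes the product of two simple submodules in the coordinate ring of any affine spherical variety. As an application, we determine the reduced Alexeev--Brion moduli scheme for every~$\Gamma$. Examples show that its components can meet according to any simplicial complex and that its dimension can depend on a Pell equation.
\end{abstract}

\maketitle

\section{Introduction}

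The ground field $\Bbbk$ is algebraically closed and has characteristic zero.

Let $G$ be a connected reductive group. An irreducible affine $G$-variety $X$ is \textit{multiplicity-free} if no simple $G$-module occurs twice in~$\Bbbk[X]$. Then
\[
\Bbbk[X]=\bigoplus_{\lambda\in\Gamma_X}\Bbbk[X]_\lambda,
\]
where $\Bbbk[X]_\lambda$ is simple of highest weight $\lambda$ and $\Gamma_X$ is a finitely generated monoid of dominant weights, the \textit{weight monoid}. The variety is normal, or \textit{spherical}, exactly when $\Gamma_X$ is \textit{saturated}: $\Gamma_X=\ZZ\Gamma_X\cap\QQ^+\Gamma_X$. A \textit{tail} of $X$ is a weight $\lambda+\mu-\nu$ such that
\begin{equation}\label{eq_product}
\Bbbk[X]_\nu\subset\Bbbk[X]_\lambda\,\Bbbk[X]_\mu .
\end{equation}
The tails generate the \textit{root monoid}~$\Xi_X$. The primitive vectors of $\ZZ\Gamma_X$ on the extremal rays of $\QQ^+\Xi_X$ form the set $\Sigma_X$ of \textit{spherical roots}.

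The pair $(\Gamma_X,\Sigma_X)$ determines~$X$. This is due to Losev~\cite{Lo2} for normal $X$ and to Avdeev and Cupit-Foutou~\cite{ACF2} in general. In~\cite{ACF1} the latter authors raised the problem of finding, for a given $\Gamma$, all sets $\Sigma$ such that the pair $(\Gamma,\Sigma)$ occurs. They solved it for saturated~$\Gamma$, as did Bravi and Van Steirteghem~\cite{BVS}. Both solutions rest on the Luna--Vust theory, which treats normal varieties only.

In this paper we solve the problem for every finitely generated $\Gamma$ (Theorem~\ref{thm_main}). A set $\Sigma$ occurs for $\Gamma$ if and only if it occurs for the saturation of $\Gamma$ and finitely many rational numbers vanish. These numbers are given by an explicit formula in terms of $\Gamma$ and~$\Sigma$.

To pass from normal to arbitrary varieties one has to know exactly when~\eqref{eq_product} holds. For a group, this is the decomposition of tensor products, in terms of which Vinberg~\cite{Vi} described non-normal reductive monoids. For symmetric spaces the answer is encoded in the Jacobi polynomials of Heckman and Opdam, and for spherical modules in Knop's interpolation polynomials~\cite{Kn00}. Bravi and Gandini~\cite{BG} treated reductive spherical pairs of type~$\mathsf A$, in part conditionally on a conjecture of Stanley, and pointed out that the general problem is open even for affine homogeneous spaces. Our Theorem~\ref{thm_rule} decides~\eqref{eq_product} for every affine spherical variety from its spherical roots and colors. For a group it reduces to multiplying Weyl numerators. Like that procedure it involves cancellation, so it does not settle the conjectures of~\cite{BG}.

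The proof uses harmonic analysis and borrows several ideas. Detecting~\eqref{eq_product} by structure constants of spherical functions goes back to Ruitenburg~\cite{Ru}. We expand spherical functions into series as Harish-Chandra did (see~\cite[Ch.~IV]{He}). The coefficients form a cocycle computed in rank one from the colors, as in the $p$-adic formula of Sakellaridis~\cite{Sa}, and our reduction to rank one is an elementary form of the constant term construction (compare~\cite{DKS}). The poles and residues of the series behave as in the Heckman--Opdam theory (see~\cite{Op,IS}). We recover the series from their residues by a recursion of the kind introduced by Zamolodchikov~\cite{Za}, so that no formula for the radial Laplacian is needed.

As an application, we determine for every $\Gamma$ the reduced scheme underlying the moduli scheme $\mathrm M_\Gamma$ of Alexeev and Brion~\cite{AB}, and hence its irreducible components (Theorem~\ref{thm_moduli}). For saturated $\Gamma$, whether $\Sigma$ occurs is decided by linear conditions on pairs of spherical roots. Both features disappear in general: the sets that occur can form any simplicial complex (Example~\ref{ex_complex}), and the answer can depend on a Pell equation (Example~\ref{ex_pell}).

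\subsection*{Organization of the paper}
Notation is fixed in \S\,\ref{sec_notation}, and \S\,\ref{sec_general} contains the background on multiplicity-free varieties. The multiplication rule is stated in \S\,\ref{sec_rule} and proved in \S\,\ref{sec_proof}. The classification follows in \S\,\ref{sec_classification}. Moduli schemes and examples are the subject of \S\,\ref{sec_moduli}.

\section{Notation and conventions}\label{sec_notation}

$\ZZ^+$, $\QQ^+$ are the sets of non-negative integers and rationals;

$B=TU$ is a Borel subgroup of $G$, and $U^-$ is opposite to~$U$;

$H_u$ is the unipotent radical of a group~$H$;

$\Pi$ is the set of simple roots, and $\hgt$ is the height with respect to~$\Pi$;

$\rho$ is the half-sum of the positive roots;

$(\cdot\,,\cdot)$ is a rational inner product on weights, invariant under the Weyl group;

$\Gamma^\perp$ is the set of simple roots orthogonal to a set of weights~$\Gamma$;

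$\Gamma^\sat=\ZZ\Gamma\cap\QQ^+\Gamma$;

$\Ga$ is Euler's gamma function, and $(s)_n=s(s+1)\cdots(s+n-1)$;

${}_2F_1$ is the Gauss hypergeometric function.

All monoids of dominant weights are finitely generated.

\section{Generalities on multiplicity-free affine $G$-varieties}\label{sec_general}

\subsection{Normal varieties}\label{subsec_normal}

Let $\Gamma$ be saturated. Let $\mathcal K$ be the cone dual to $\QQ^+\Gamma$, and let $\mathcal K^1\subset\Hom(\ZZ\Gamma,\ZZ)$ be the set of primitive generators of its extremal rays. We restrict coroots to~$\ZZ\Gamma$. Among the spherical roots $\sigma$ of $G$ that are compatible with the lattice $\ZZ\Gamma$ (they are listed in~\cite[Table~1 and Definition~6.1]{ACF1}), let $\Sigma(\Gamma)$ consist of those with one of the following properties:
\begin{itemize}
\item $\sigma\notin\Pi$, and each element of $\mathcal K^1$ that is positive on $\sigma$ is a positive multiple of a simple coroot;
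\item $\sigma\in\Pi$ and $\sigma^\vee=\varrho^+_\sigma+\varrho^-_\sigma$, where $\varrho^\pm_\sigma\in\mathcal K$ are integral, $\varrho^\pm_\sigma(\sigma)=1$, and no other element of $\mathcal K^1$ is positive on~$\sigma$.
\end{itemize}
A set $\Sigma\subset\Sigma(\Gamma)$ is \textit{admissible} for $\Gamma$ if, for $\alpha\in\Sigma\cap\Pi$, $\varrho\in\{\varrho^\pm_\alpha\}$ and $\sigma\in\Sigma$, the inequality $\varrho(\sigma)>0$ implies $\sigma\in\Pi$ and $\varrho\in\{\varrho^\pm_\sigma\}$.

\begin{theorem}[{\cite[Theorem~6.9]{ACF1}, \cite[Theorem~1.2]{Lo2}}]\label{thm_normal}
An affine spherical $G$-variety with weight monoid $\Gamma$ and set of spherical roots $\Sigma$ exists if and only if $\Sigma$ is admissible for~$\Gamma$. It is unique up to isomorphism.
\end{theorem}

We denote this variety by $X(\Gamma,\Sigma)$. Its \textit{colors} are the $B$-stable prime divisors of the open $G$-orbit. For a color $D$ and $\lambda\in\ZZ\Gamma$, let $\lambda_D$ be the order along $D$ of a rational $B$-eigenfunction of weight~$\lambda$. The set $\DD$ of colors and the functionals $\lambda\mapsto\lambda_D$ are determined by $(\Gamma,\Sigma)$ as follows; see~\cite[\S\,2.3]{Lu} and~\cite[\S\,6.3]{ACF1}. One has $\DD=\bigcup_{\alpha\in\Pi}\DD(\alpha)$, where $\DD(\alpha)$
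\begin{itemize}
\item is empty if $\alpha\in\Gamma^\perp$;
\item consists of two colors, with functionals $\varrho^\pm_\alpha$, if $\alpha\in\Sigma$;
\item consists of one color, with functional $\alpha^\vee/2$, if $2\alpha\in\Sigma$;
\item consists of one color, with functional $\alpha^\vee$, otherwise.
\end{itemize}
Colors attached to distinct $\alpha,\alpha'$ coincide exactly when either $\alpha,\alpha'\in\Sigma$ and the two functionals agree, or $\alpha\perp\alpha'$ and $\alpha+\alpha'\in\Sigma\cup2\Sigma$.

Let $S$ be obtained from $\Sigma$ by doubling the following elements: those not in $\ZZ\Pi$; the roots $\alpha_1+\dots+\alpha_r$ with support of type $\mathsf B_r$, $r\ge2$, and $\alpha_r\in\Gamma^\perp$; the roots $2\alpha_1+\alpha_2$ with support of type~$\mathsf G_2$. The next statement combines results of \cite{Kn96,Lo1,ACF2}; see~\cite[Theorems~3.1, 3.3, 7.8]{ACF1}.

\begin{theorem}\label{thm_root_monoid}
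The root monoid of $X(\Gamma,\Sigma)$ is freely generated by a base of a root system. This base is obtained from $S$ by doubling each $\alpha\in S\cap\Pi$ with $\varrho^+_\alpha=\varrho^-_\alpha$.
\end{theorem}

\subsection{A base point}

We use the local structure theorem of~\cite{BLV} in the following form. Let $f$ be a regular $B$-eigenfunction on an affine $G$-variety $Z$, let $P$ be the stabilizer of $\Bbbk f$, and let $P^-$ be the opposite parabolic subgroup. If $Z'\subset Z_f$ is the common zero set of $\mathfrak p_u^-f$, then $P_u\times Z'\to Z_f$ is an isomorphism.

\begin{lemma}\label{lem_point}
Let $X$ be a multiplicity-free affine $G$-variety. Its open $B$-orbit contains a point $o$ with the following property: if $v\in\Bbbk[X]_\lambda$ has $T$-weight $\lambda-\tau$ and $v(o)\ne0$, then $\tau\in\Xi_X$.
\end{lemma}

\begin{proof}
Choose $\chi\in\Gamma_X$ with $\chi^\perp=\Gamma_X^\perp$ and a highest weight vector $f\in\Bbbk[X]_\chi$. Let $o$ be a point of the open $B$-orbit at which $\mathfrak p_u^-f$ vanishes. Consider the finitely generated graded algebra
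\[
\mathcal R=\bigoplus_{\lambda\in\Gamma_X,\ \tau\in\Xi_X}\Bbbk[X]_\lambda\, e^{\lambda+\tau}\subset\Bbbk[X]\otimes\Bbbk[\ZZ\Gamma_X],
\]
and apply the local structure theorem to $Z=\Spec\mathcal R$ and~$fe^\chi$. Each space $\Bbbk[X]_\lambda^{P_u}$ is the highest weight line. Hence every pair ($T$-weight, degree) occurring in $\Bbbk[Z']\simeq(\mathcal R^{P_u})_{fe^\chi}$ has the form $(\nu,\nu+\tau)$ with $\tau\in\Xi_X$. The function $ve^\lambda$ gives the pair $(\lambda-\tau,\lambda)$, and it does not vanish at the image of $(o,1)$, which lies in~$Z'$.
\end{proof}

\begin{corollary}\label{cor_normalization}
The normalization $\widetilde X$ of $X$ has weight monoid $\Gamma_X^\sat$ and root monoid~$\Xi_X$. In particular, $\widetilde X=X(\Gamma_X^\sat,\Sigma_X)$.
\end{corollary}

\begin{proof}
The algebra $\Bbbk[\widetilde X]^U$ is the normalization of $\Bbbk[X]^U$, which gives the first claim. For $\lambda\in\Gamma_X^\sat$, let $f_\lambda\in\Bbbk[\widetilde X]_\lambda$ be the highest weight vector with $f_\lambda(o)=1$, and put $F_\lambda(u)=(uf_\lambda)(o)$ for $u\in U^-$. The algebra $\Bbbk[U^-]$ is graded by $\ZZ^+\Pi$, and the lemma says that for $\lambda\in\Gamma_X$ all components of $F_\lambda$ have degrees in~$\Xi_X$. Since $F_\lambda$ is multiplicative in $\lambda$ and has constant term~$1$, the same holds for $\lambda\in\Gamma^\sat_X$. If $\lambda+\mu-\nu$ is a tail of $\widetilde X$, then $f_\nu$ is a sum of products $vv'$ of weight $\nu$, where $v\in\Bbbk[\widetilde X]_\lambda$ and $v'\in\Bbbk[\widetilde X]_\mu$ are weight vectors. One of these products is nonzero at~$o$, so $\lambda+\mu-\nu\in\Xi_X$. The inclusion $\Xi_X\subset\Xi_{\widetilde X}$ is clear.
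\end{proof}

\section{The multiplication rule}\label{sec_rule}

In this section $\Gamma$ is saturated, $\Sigma$ is admissible for it, and $\DD$, $S$ are as in~\S\,\ref{subsec_normal}.

\subsection{Factors of rank one}

On $\CC^\DD$, with coordinates $\lambda_D$, define for $\alpha\in\Pi$ the linear form $\alpha^\vee(\lambda)=\sum_{D\in\DD(\alpha)}\lambda_D$, multiplied by $2$ if $2\alpha\in\Sigma$. Put $(\alpha,\lambda)=(\alpha,\alpha)\alpha^\vee(\lambda)/2$ and extend linearly in the first argument. The map $\ZZ\Gamma\to\ZZ^\DD$, $\lambda\mapsto(\lambda_D)$, respects these pairings. It is therefore injective on $\ZZ S$, and we regard $\ZZ S$ as a sublattice of~$\ZZ^\DD$. A function on $\ZZ^\DD$ is evaluated at a weight by means of this map.

The set $S$ is a base of a reduced root system $R$ (apply Theorem~\ref{thm_root_monoid} to the variety of \S\,\ref{subsec_reduction}). Let $R^+$ be its set of positive roots and $W$ its Weyl group. For $\beta\in R$ put
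\[
\beta^\vee(\lambda)=\frac{2(\beta,\lambda)}{(\beta,\beta)},\qquad
z_\beta(\lambda)=\beta^\vee(\lambda)+\frac{2(\beta,\rho)}{(\beta,\beta)}.
\]
The group $W$ acts on $\CC^\DD$ linearly by $s_\beta\lambda=\lambda-\beta^\vee(\lambda)\beta$ and affinely by $s_\beta\cdot\lambda=\lambda-z_\beta(\lambda)\beta$.

By \S\,\ref{subsec_normal} and the list~\cite[Table~1]{ACF1}, each $\sigma\in S$ is of one of three kinds.
\begin{enumerate}[label=(\Roman*)]
\item $\sigma$ is a root of $G$ with support of type $\mathsf A_r$, $r\ge1$. Exactly two coordinates $\sigma_D,\sigma_{D'}$ are positive, both equal~$1$, and $\sigma^\vee(\lambda)=\lambda_D+\lambda_{D'}$.
\item $\sigma$ is a root of $G$ with support of type $\mathsf B_r$, $\mathsf C_r$, $\mathsf F_4$ or $\mathsf G_2$, of height $r$, $2r-2$, $8$ or $2$ respectively. Exactly one coordinate $\sigma_D$ is positive, and it equals~$1$.
\item $\sigma$ is not a root of~$G$. Exactly one coordinate $\sigma_D$ is positive, it equals~$2$, and $\sigma^\vee(\lambda)=\lambda_D$. Moreover, $z_\sigma(0)\ge1/2$.
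\end{enumerate}
Choose $D$ with $\sigma_D>0$ and define two affine functions of~$\lambda$:
\begin{equation}\label{eq_ab}
(a_\sigma,b_\sigma)=
\begin{cases}
(\lambda_D,\ z_\sigma(\lambda)-\lambda_D-\hgt\sigma)&\text{if $\sigma$ is a root of $G$},\\
(\lambda_D/2,\ (\lambda_D-1)/2)&\text{otherwise}.
\end{cases}
\end{equation}
For kind (I) this gives $b_\sigma=\lambda_{D'}$. In all cases $z_\sigma-a_\sigma-b_\sigma$ is a constant $\kappa_\sigma\ge1$. Put
\begin{equation}\label{eq_gamma}
\gamma_\sigma=\frac{\Ga(-z_\sigma)\Ga(z_\sigma-a_\sigma)\Ga(z_\sigma-b_\sigma)}{\Ga(z_\sigma)\Ga(-a_\sigma)\Ga(-b_\sigma)}.
\end{equation}
Translation by $\eta\in\ZZ^\DD$ preserves $z_\sigma$ and the pair $\{a_\sigma,b_\sigma\}$ modulo~$\ZZ$. Hence $\gamma_\sigma(\lambda+\eta)/\gamma_\sigma(\lambda)$ is a rational function over~$\QQ$.

\begin{lemma}\label{lem_transversal}
If $\beta\in R\setminus\{\pm\sigma\}$, then $\gamma_\sigma$ has no zero or pole along a hyperplane $z_\beta=\mathrm{const}$.
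\end{lemma}

\begin{proof}
The linear parts of the arguments in~\eqref{eq_gamma} are multiples of $\sigma^\vee(\lambda)$, $\lambda_D$ or $(s_\sigma\lambda)_D$. Replacing $\beta$ by $\pm\beta$ or $\pm s_\sigma\beta$, it suffices to show that $\beta=\sigma$ whenever $\beta\in R^+$ and $\beta^\vee$ is proportional to~$\lambda_D$. Every simple coroot of $R$ is a non-negative combination of the coordinates. So each one that occurs in $\beta^\vee$ is a positive multiple of $\lambda_D$, is positive on $\sigma$, and thus equals~$\sigma^\vee$.
\end{proof}

\subsection{Statement of the rule}

That the following definitions make sense is part of Theorem~\ref{thm_rule}. Define meromorphic functions $\gamma_w$, $w\in W$, by
\begin{equation}\label{eq_cocycle}
\gamma_1=1,\qquad\gamma_{s_\sigma w}(\lambda)=\gamma_\sigma(w\cdot\lambda)\,\gamma_w(\lambda)\quad(\sigma\in S).
\end{equation}
For $\beta\in R^+$ and an integer $n\ge1$, choose $w$ with $w\beta=\sigma\in S$ and define a rational function on the hyperplane $z_\beta=n$ by
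\begin{equation}\label{eq_r}
r_{\beta,n}(\lambda)=\frac{(-1)^n\,(-a_\sigma(w\cdot\lambda))_n\,(-b_\sigma(w\cdot\lambda))_n}{n!\,(n-1)!}\cdot\frac{\gamma_w(\lambda)}{\gamma_w(\lambda-n\beta)}.
\end{equation}
Fix $\xi\in\QQ^\DD$ with positive coordinates such that no coordinate of any $w\xi$ is zero. Define rational functions $\psi_\tau$ on $\CC^\DD$ by $\psi_0=1$, $\psi_\tau=0$ for $\tau\notin\ZZ^+S$, and otherwise
\begin{equation}\label{eq_psi}
\psi_\tau(\lambda)=\sum_{\beta\in R^+,\ n\ge1}\frac{r_{\beta,n}(\lambda')\,\psi_{\tau-n\beta}(\lambda'-n\beta)}{z_\beta(\lambda)-n},
\qquad\lambda'=\lambda-\frac{z_\beta(\lambda)-n}{\beta^\vee(\xi)}\,\xi .
\end{equation}
The sum is finite. Finally, for $\lambda\in(\ZZ^+)^\DD$ and $\tau\in\ZZ^+S$ put
\begin{equation}\label{eq_m}
m_\tau(\lambda)=\lim_{t\to0}\sum_{w\in W}\gamma_w(\lambda+t\xi)\,\psi_{\tau+w\cdot\lambda-\lambda}\bigl(w\cdot(\lambda+t\xi)\bigr),
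\end{equation}
and form the formal series $P_\lambda=\sum_\tau m_\tau(\lambda)e^{\lambda-\tau}$.

\begin{theorem}\label{thm_rule}
Let $X=X(\Gamma,\Sigma)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functions \eqref{eq_cocycle}--\eqref{eq_psi} are well defined. The limits~\eqref{eq_m} exist and are rational numbers.
\item For $\lambda,\mu\in(\ZZ^+)^\DD$ there are unique $c_{\lambda\mu}^\nu\in\QQ^+$ such that
\[
P_\lambda P_\mu=P_0\sum_\nu c^\nu_{\lambda\mu}P_\nu,
\]
where $\nu$ runs over the finite set $(\ZZ^+)^\DD\cap(\lambda+\mu-\ZZ^+S)$.
\item For $\lambda,\mu,\nu\in\Gamma$ one has $\Bbbk[X]_\nu\subset\Bbbk[X]_\lambda\Bbbk[X]_\mu$ if and only if $\lambda+\mu-\nu\in\ZZ^+S$ and $c^\nu_{\lambda\mu}\ne0$.
\end{enumerate}
\end{theorem}

Since $m_0=1$, the numbers $c^\nu_{\lambda\mu}$ are found successively by comparing coefficients. Lemma~\ref{lem_rational} removes the gamma function from~\eqref{eq_m}, so each of them is computed by finitely many operations with rational functions over~$\QQ$.

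\begin{example}
If $X$ is a reductive group with the two-sided action, then $\gamma_\sigma=-4^{-z_\sigma}$ and all $r_{\beta,n}$ vanish. After a rescaling of the variables, $P_\lambda$ is the Weyl numerator $\sum_w\det(w)e^{w\cdot\lambda}$.
\end{example}

\begin{example}
Let $X=\SL_2^3/\SL_2$. Here $S=\{\alpha_1,\alpha_2,\alpha_3\}$, and there are three colors $D_{12},D_{13},D_{23}$. Take $\xi=(1,1,1)$ and $\omega=(1,0,0)$. At the points $0,\omega,2\omega$ the coefficients $m_{\alpha_1}$ and $m_{\alpha_2}$ equal $0,\frac14,\frac12$, and $m_{\alpha_1+\alpha_2}$ equals $-\frac14,\frac5{16},0$. Hence $c^0_{\omega\omega}=2\cdot\frac5{16}+2\cdot\frac1{16}+\frac14=1$. Indeed, $\Bbbk[X]_\omega$ is spanned by the entries of a matrix of determinant~$1$, so its square contains the constants.
\end{example}

\section{Proof of the multiplication rule}\label{sec_proof}

\subsection{Reductions}\label{subsec_reduction}

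By Theorem~\ref{thm_normal}, the variety $X$ comes from $\overline\QQ$ by extension of scalars. Such an extension does not affect~\eqref{eq_product}, so we assume $\Bbbk=\CC$.

We next make the colors principal, as in~\cite{Br}. Replace $G$ by a finite cover with $\CC[G]$ factorial, and let $G/H$ be the open orbit of~$X$. The preimage of a color $D$ in $G$ has an equation $F_D$, and $F_D(gh)=\chi_D(h)F_D(g)$ for a character $\chi_D$ of~$H$. Embed $H$ in $\widehat G=G\times(\CC^\times)^\DD$ by $h\mapsto(h,(\chi_D(h)^{-1})_D)$, and put $Y=\widehat G/H$. This is a principal torus bundle over $G/H$, so it is quasi-affine and spherical. Its colors and its valuation cone are the preimages of those of~$G/H$. The color over $D$ is the divisor of the function $(g,t)\mapsto t_DF_D(g)$; let $\omega_D$ be the weight of this function. The weight lattice of $Y$ is $\Lambda=\ZZ\Gamma\oplus\bigoplus_D\ZZ\omega_D$, and its weight monoid is
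\[
\Lambda_+=\{\lambda\in\Lambda\mid\lambda_D\ge0\text{ for all }D\}=\Lambda_0\oplus\bigoplus_D\ZZ^+\omega_D,
\]
where $\Lambda_0$ is the kernel of $\Lambda\to\ZZ^\DD$. By Theorem~\ref{thm_root_monoid}, the root monoid of $\Spec\CC[Y]$ is~$\ZZ^+S$.

As $\CC[X]\subset\CC[Y]$, it suffices to study the products of the modules $V_\lambda=\CC[Y]_\lambda$. From now on we write $G$ for~$\widehat G$. The two actions of $W$ are defined on $\Lambda_\CC$ by the same formulas as before. We pull back the functions of \S\,\ref{sec_rule} to $\Lambda_\CC$ and lift $\xi$ to~$\Lambda_\QQ$.

\subsection{Functions invariant under a compact form}\label{subsec_invariant}

Let $o\in Y$ be as in Lemma~\ref{lem_point}, and let $f_\lambda$ be the $B$-eigenfunction of weight $\lambda\in\Lambda$ with $f_\lambda(o)=1$. Choose a maximal compact subgroup $K\subset G$ containing that of~$T$. Give $V_\lambda$ the $K$-invariant Hermitian form with $\|f_\lambda\|=1$, and put $p_\lambda=\sum_i|v_i|^2$ for an orthonormal basis $(v_i)$ of~$V_\lambda$. These functions are positive on~$Y$. They form a basis of the algebra $\mathcal A=(\CC[Y]\otimes\overline{\CC[Y]})^K$, which separates the $K$-orbits. Write
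\[
p_\lambda p_\mu=\sum_\nu n^\nu_{\lambda\mu}p_\nu .
\]
If $\mathsf m\colon V_\lambda\otimes V_\mu\to V_\nu$ is the component of the multiplication, then $\mathsf m\mathsf m^*=n^\nu_{\lambda\mu}\cdot\mathrm{id}$. Thus
\begin{equation}\label{eq_n}
n^\nu_{\lambda\mu}\ge0,\qquad n^{\lambda+\mu}_{\lambda\mu}=1,\qquad n^\nu_{\lambda\mu}\ne0\iff V_\nu\subset V_\lambda V_\mu .
\end{equation}
We shall prove that $n^\nu_{\lambda\mu}=c^\nu_{\lambda\mu}$ for a suitable choice of~$o$.

Define $x\colon Y\to\Hom(\Lambda,\RR_{>0})$ by $x^{\omega_D}=p_{\omega_D}$ and $x^\lambda=|f_\lambda|^2$ for $\lambda\in\Lambda_0$. Then $x^\lambda$ makes sense for all $\lambda\in\Lambda_\CC$. Put $u_\sigma=x^{-\sigma}$ for $\sigma\in S$. By~\eqref{eq_n}, the $x^\lambda$ with $\lambda\in\Lambda_+$ form another basis of $\mathcal A$, and $x^{-\lambda}p_\lambda$ is a polynomial in the $u_\sigma$ with constant term~$1$.

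Let $h\in T$ be an element on which all characters are positive, and put $s=(\sigma(h))_{\sigma\in S}$. By Lemma~\ref{lem_point}, the functional
\begin{equation}\label{eq_ev}
V_\lambda\to\CC,\qquad v\mapsto h^\lambda v(ho),
\end{equation}
is polynomial in~$s$. It takes the value $1$ on $f_\lambda$, and at $s=0$ it kills the other weight spaces. Consequently
\begin{equation}\label{eq_N}
x^\lambda(gho)=h^{-2\lambda}N(g,s)^\lambda\qquad(g\in G)
\end{equation}
for a real analytic map $N\colon G\times\RR^S\to\Hom(\Lambda,\RR_{>0})$. Since weight spaces are orthogonal, $N(1,s)$ is analytic in the squares of the coordinates of~$s$, and $N(1,0)=1$. By the inverse function theorem, for small $\epsilon$ the map $x$ has an analytic section over the domain $\mathcal U$ given by $u_\sigma<\epsilon$, $\sigma\in S$. So on $x^{-1}(\mathcal U)$ every $K$-invariant real analytic function is an analytic function of~$x$.

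\subsection{Harish-Chandra series}

We use Knop's Harish-Chandra isomorphism~\cite{Kn94}: for every polynomial $q$ on $\Lambda_\CC$ invariant under the affine action of $W$, there is a $G$-invariant differential operator $L_q$ on $Y$, of order $\deg q$, that acts on each $V_\lambda$ by the scalar $q(\lambda)$.

Regarded as a holomorphic operator, $L_q$ satisfies $L_qp_\lambda=q(\lambda)p_\lambda$. By the chain rule, it acts on functions of $x$ as a differential operator with coefficients in~$\mathcal A$. Thus
\[
L_q=\sum_{\tau\in\ZZ^+S}x^{-\tau}q_\tau(\theta),\qquad q_0=q,\quad\deg q_\tau\le\deg q,
\]
where the sum is finite and $q_\tau(\theta)x^\lambda=q_\tau(\lambda)x^\lambda$. These operators commute. Since they preserve~$\mathcal A$,
\begin{equation}\label{eq_cutoff}
q_\tau(\lambda)=0\quad\text{if }\lambda\in\Lambda_+\text{ and }\lambda-\tau\notin\Lambda_+ .
\end{equation}
One of them is the Casimir operator $\Omega=\sum x^{-\tau}\Omega_\tau(\theta)$, with $\Omega_0(\lambda)=(\lambda,\lambda+2\rho)$.

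Consider a series $\Phi_\lambda=\sum_{\tau\in\ZZ^+S}\phi_\tau(\lambda)x^{\lambda-\tau}$ with $\phi_0=1$. The equation $L_q\Phi_\lambda=q(\lambda)\Phi_\lambda$ reads
\begin{equation}\label{eq_recursion}
\bigl(q(\lambda)-q(\lambda-\tau)\bigr)\phi_\tau(\lambda)=\sum_{\tau'\ne0}q_{\tau'}(\lambda-\tau+\tau')\,\phi_{\tau-\tau'}(\lambda).
\end{equation}
For $\Omega$ the factor on the left is $\delta_\tau(\lambda)=(\tau,2\lambda+2\rho-\tau)$, so this equation defines rational functions~$\phi_\tau$. By commutativity and uniqueness, \eqref{eq_recursion} then holds for all~$q$. For fixed $\tau\ne0$, the form $(\tau,\lambda)$ is a nonzero non-negative combination of the~$\lambda_D$. Hence $\phi_\tau(\lambda)$ is the coefficient of $x^{\lambda-\tau}$ in $p_\lambda$ when $\lambda\in\Lambda_+$ and all $\lambda_D$ are large.

\begin{lemma}\label{lem_poles}
The $\phi_\tau$ have only simple poles, along the hyperplanes $z_\beta=n$ with $\beta\in R^+$ and $n\in\ZZ$, $n\ge1$. On such a hyperplane,
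\[
\Res_{z_\beta=n}\Phi_\lambda=\tilde r_{\beta,n}(\lambda)\,\Phi_{\lambda-n\beta}
\]
for a rational function $\tilde r_{\beta,n}$.
\end{lemma}

\begin{proof}
Fix a hyperplane. Call $\tau\in\ZZ^+S\setminus\{0\}$ resonant if $q(\lambda)=q(\lambda-\tau)$ on it for all~$q$. In that case $\lambda-\tau=w\cdot\lambda$ on the hyperplane for a single~$w$, which must be a reflection~$s_\beta$, $\beta\in R^+$. Then the hyperplane is $z_\beta=n$ and $\tau=n\beta$. Here $n$ is a positive integer because $\beta$ is primitive in~$\ZZ S$.

By~\eqref{eq_recursion}, the order of the pole cannot increase at a non-resonant~$\tau$. At $\tau=n\beta$ the equation for $\Omega$ allows a simple pole at most. This proves the first claim. Put $\tilde r_{\beta,n}=\Res\phi_{n\beta}$. The difference of the two sides of the asserted identity satisfies~\eqref{eq_recursion} and has zero coefficients at $\tau=0$ and $\tau=n\beta$, so it vanishes.
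\end{proof}

\begin{lemma}\label{lem_basis}
For small $\epsilon$, the series $x^{-\lambda}\Phi_\lambda$ converges on the polydisc $|u_\sigma|<\epsilon$, and its sum is meromorphic in~$\lambda$. If no $z_\beta(\lambda)$ is an integer, the functions $\Phi_{w\cdot\lambda}$, $w\in W$, form a basis of the analytic solutions on $\mathcal U$ of the system $L_q\varphi=q(\lambda)\varphi$.
\end{lemma}

\begin{proof}
Choose basic invariants $q$ and a homogeneous basis $\pi_1=1,\dots,\pi_{|W|}$ of the polynomials modulo their leading forms. These forms are the principal symbols of the $L_q$ at $u=0$. So for $u$ in a small polydisc, the $\pi_j$ still span the polynomials of degree at most $1+\max\deg\pi_j$ modulo the principal symbols. By induction on the order, for every solution $\varphi$ the vector $\mathbf v=(\pi_j(\theta)\varphi)_j$ satisfies a system $\theta_i\mathbf v=M_i(u,\lambda)\mathbf v$. Here the $\theta_i$ are the logarithmic coordinate vector fields, and the matrices $M_i$ are holomorphic in $u$ and polynomial in~$\lambda$. Thus there are at most $|W|$ independent solutions.

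For $\varphi=\Phi_\lambda$, write $\mathbf v=x^\lambda\sum_d\mathbf v_d$ with $\mathbf v_d$ homogeneous of degree $d$ in~$u$. A linear combination of the equations takes the form $(d-M^{(0)})\mathbf v_d=\sum_{j\ge1}M^{(j)}\mathbf v_{d-j}$, where $\sum_jM^{(j)}$ converges on the polydisc. Locally uniformly in $\lambda$, one has $(d-M^{(0)})^{-1}=O(1/d)$ for large~$d$. After clearing the denominators of finitely many $\mathbf v_d$, the usual majorant argument gives convergence. Finally, the series $\Phi_{w\cdot\lambda}$ are independent because their leading exponents are distinct.
\end{proof}

\subsection{Degenerations of rank one}

Fix $\sigma\in S$ and $D$ as in~\eqref{eq_ab}. In this subsection we drop the index $\sigma$ from $u$, $z$, $a$,~$b$. Discard from the multiplication of $\CC[Y]$ all components whose tail is not a multiple of~$\sigma$. The result is the algebra of an affine spherical variety $X_\sigma$ with weight monoid $\Lambda_+$ and root monoid $\ZZ^+\sigma$; see~\cite[\S\,3.3]{ACF1}. On its open orbit $Y_\sigma$ define $p_\lambda$ and $x$ by the same Hermitian forms. The structure constants are truncated in the same way as the multiplication. So $\Omega$ acts there as $\sum_ju^j\Omega_{j\sigma}(\theta)$, and the corresponding series is $\Phi^\sigma_\lambda=\sum_j\phi_{j\sigma}(\lambda)x^{\lambda-j\sigma}$.

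\begin{proposition}\label{prop_rank_one}
The point $o$ can be chosen so that the following holds for every $\sigma\in S$. There is $\vartheta\in\RR$ such that $1-\vartheta u>0$ on $Y_\sigma$, the range of $\tilde u=u/(1-\vartheta u)$ on $Y_\sigma$ is $(0,1]$, and
\[
\Phi^\sigma_\lambda=x^\lambda(1-\vartheta u)^a\,{}_2F_1(-a,-b;1-z;\tilde u).
\]
\end{proposition}

\begin{proof}
\textit{Step}~1: \textit{the range of $u$.} The variety $X_\sigma$ is closed in $\prod_{D'}V_{\omega_{D'}}^*\times\Hom(\Lambda_0,\CC^\times)$. By the local structure theorem, $Y_\sigma$ is the subset where all $p_{\omega_{D'}}$ are positive. Hence $x$ is proper on $Y_\sigma$, and its nonempty fibers are $K$-orbits. The group $\Hom(\Lambda/\ZZ\sigma,\CC^\times)$ acts on $Y_\sigma$ by rescaling the~$V_\lambda$. The quotient $G/H_\sigma$ has weight lattice $\ZZ\sigma$ and spherical root~$\sigma$. The function $u$ descends to a proper map $G/H_\sigma\to(0,\infty)$ whose nonempty fibers are $K$-orbits.

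By~\eqref{eq_N} for $Y_\sigma$, the function $u$ takes arbitrarily small values. It is also bounded. Indeed, the Cartan product of nonzero vectors is nonzero, so by compactness each ratio $p_\nu/x^\nu$ lies between two positive constants. Since $\sigma$ is a tail, $p_\lambda p_\mu\ge\mathrm{const}\cdot p_{\lambda+\mu-\sigma}$ for some $\lambda,\mu$, which bounds~$u$. Thus the range of $u$ is an interval $(0,u_0]$. The maximum is attained on a single $K$-orbit $M\subset G/H_\sigma$.

\textit{Step}~2: \textit{the symbol.} Let $\eta_i$ be the real vector fields given by an orthonormal basis of $\sqrt{-1}\,\mathfrak k$. On $K$-invariant functions $\Omega=\frac14\sum\eta_i^2$. The $\eta_i$ and $\mathfrak k$ span all tangent spaces, so for such a real function $\varphi$ the expression
\[
|d\varphi|^2:=\tfrac14\sum(\eta_i\varphi)^2=\tfrac12\Omega(\varphi^2)-\varphi\,\Omega\varphi
\]
is locally comparable to the squared Riemannian norm of~$d\varphi$. We have $|du|^2=u^2Q(u)$, where the $j$th coefficient of the polynomial $Q$ is the value at $\sigma$ of the quadratic part of~$\Omega_{j\sigma}$.

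Now use~\eqref{eq_cutoff} and $\deg\Omega_{j\sigma}\le2$. For kinds (I) and (III), $\Omega_\sigma$ is a constant multiple of $ab$, and $\Omega_{j\sigma}=0$ for $j\ge2$. For kind (II), $\Omega_\sigma$ is divisible by $a$, $\Omega_{2\sigma}$ is a constant multiple of $a(a-1)$, and $\Omega_{j\sigma}=0$ for $j\ge3$. Since $Q\ge0$ on $(0,u_0]$ and $Q(u_0)=0$, we get
\[
Q(u)=(\sigma,\sigma)(1-u/u_0)(1-\vartheta u),\qquad\vartheta\le1/u_0,
\]
with $\vartheta=0$ for kinds (I) and (III). Put $v=u_0-u$. If $\vartheta=1/u_0$, then $|dv|=O(v)$, and Gronwall's inequality gives $v\equiv0$, which is absurd. So $\vartheta<1/u_0$, and $|dv|^2=cv+O(v^2)$ with $c>0$.

\textit{Step}~3: \textit{the hypergeometric equation.} Moving $o$ in its $T$-orbit multiplies the functions $u_\sigma$ by arbitrary independent positive constants. We use this to arrange that $\max\tilde u=1$ for all~$\sigma$. Put $\tilde x^\lambda=x^\lambda(1-\vartheta u)^{\lambda_D}$, so that $\tilde x^{-\sigma}=\tilde u$. For kind (II) this replaces the generator $x^{\omega_D}$ by $x^{\omega_D}-\vartheta x^{\omega_D-\sigma}$, where $x^{\omega_D-\sigma}$ is a monomial in the other generators. Hence~\eqref{eq_cutoff}, and the shape of $\Omega$ found in Step~2, persist in the new coordinates. Now $|d\tilde u|^2=(\sigma,\sigma)\tilde u^2(1-\tilde u)$, and therefore
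\[
\Omega\,\tilde x^\lambda=\Omega_0(\lambda)\,\tilde x^\lambda-(\sigma,\sigma)\,a(\lambda)b'(\lambda)\,\tilde x^{\lambda-\sigma}
\]
for an affine function $b'$ with $b'(\lambda-\sigma)=b'(\lambda)-1$. For kinds (I) and (III) we have $b'=b$. Since $\delta_{j\sigma}=j(\sigma,\sigma)(z-j)$, the eigenvalue equation for $\tilde x^\lambda\varphi(\tilde u)$ is the hypergeometric equation with parameters $(-a,-b';1-z)$. Its exponents at $\tilde u=1$ are $0$ and $1-(z-a-b')$. It remains to show that $z-a-b'=\hgt\sigma$ for kind~(II).

\textit{Step}~4: \textit{the exponent.} Let $m$ be the real codimension of~$M$. Near $M$ the gradient of $\sqrt v$ is bounded below, so $v\ge\mathrm{const}\cdot\operatorname{dist}(\cdot,M)^2$. Thus the Hessian $\mathsf H=(\frac14\eta_i\eta_jv)$ at a point of $M$ has rank~$m$. The relation $|dv|^2=cv+O(v^2)$ gives $\mathsf H^2=\frac c2\mathsf H$, whence $\Omega v=\operatorname{tr}\mathsf H=mc/2$ on~$M$. Since $dv=0$ on $M$, the eigenvalue equation for $x^\lambda\varphi(v)$ has the form
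\[
(cv+O(v^2))\varphi''+(mc/2+O(v))\varphi'+O(1)\varphi=0 .
\]
Its exponents are $0$ and $1-m/2$, so $z-a-b'=m/2$.

The proper function $u$ has no critical points outside $M$, so $G/H_\sigma$ is homotopy equivalent to~$M$. By~\cite{Mo}, it is also homotopy equivalent to the quotient of $K$ by a maximal compact subgroup of a conjugate of~$H_\sigma$. These two closed manifolds have the same dimension, which gives
\[
m=\dim_\CC G/H_\sigma-\dim_\CC(H_\sigma)_u .
\]
Parabolic induction does not change this number. By the classification in rank one (\cite{Ak}, \cite[Table~1]{Wa}), for kind (II) the space $G/H_\sigma$ is parabolically induced from one of the following.
\[
\begin{array}{l|c}
\text{homogeneous space}&m\\ \hline
\SO_{2r+1}/(\GL_r\ltimes\wedge^2\CC^r)&2r\\
\Sp_{2r}/(H'\times\Sp_{2r-2}),\ H'=\SL_2\text{ or its Borel subgroup}&4r-4\\
\mathsf F_4/\operatorname{Spin}_9&16\\
\mathsf G_2/(\GL_2\ltimes H'),\ H'\text{ unipotent of dimension }3&4
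\end{array}
\]
In each case $m=2\hgt\sigma$.
\end{proof}

We keep this choice of $o$ from now on.

\begin{corollary}\label{cor_bounded}
For general $\lambda$, the function $C\Phi^\sigma_\lambda+C'\Phi^\sigma_{s_\sigma\cdot\lambda}$, divided by $x^\lambda$, stays bounded as $\tilde u\to1$ only if $C'=\gamma_\sigma(\lambda)C$.
\end{corollary}

\begin{proof}
The exponents at $\tilde u=1$ are $0$ and $1-\kappa_\sigma\le0$. So the bounded solutions of the hypergeometric equation are the multiples of ${}_2F_1(-a,-b;\kappa_\sigma;1-\tilde u)$. By Gauss's connection formula, this function is $\Ga(\kappa_\sigma)$ times
\begin{multline*}
\frac{\Ga(z)}{\Ga(z-a)\Ga(z-b)}\,{}_2F_1(-a,-b;1-z;\tilde u)\\
+\frac{\Ga(-z)}{\Ga(-a)\Ga(-b)}\,\tilde u^z\,{}_2F_1(z-a,z-b;1+z;\tilde u).
\end{multline*}
The two solutions on the right correspond to $\Phi^\sigma_\lambda$ and $\Phi^\sigma_{s_\sigma\cdot\lambda}$.
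\end{proof}

\subsection{The spherical integral}

On the open $B$-orbit, $|f_\lambda|^2$ is defined for all $\lambda\in\Lambda_\CC$ by multiplicativity. Let $d(\lambda)$ be Weyl's dimension polynomial. If $\operatorname{Re}\lambda_D\ge0$ for all $D$, put
\[
E_\lambda(y)=d(\lambda)\int_K|f_\lambda|^2(ky)\,dk\qquad(y\in Y).
\]
This is continuous in $\lambda$, and holomorphic where all $\operatorname{Re}\lambda_D>0$. By Schur orthogonality, $E_\lambda=p_\lambda$ for $\lambda\in\Lambda_+$. The function $|f_\lambda|^2$ transforms by a character of $B$, so the Iwasawa decomposition and the change of variables in~\cite[Ch.~I, Lemma~5.19]{He} give
\begin{equation}\label{eq_poisson}
E_\lambda(gy)=d(\lambda)\int_K\exp\langle\lambda+2\rho,\mathcal H(k,g)\rangle\,|f_\lambda|^2(ky)\,dk ,
\end{equation}
where $\mathcal H$ is a real analytic map from $K\times G$ to the real span of the cocharacters of~$T$. In particular, $E_\lambda$ is real analytic on~$Y$.

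We use Carlson's theorem in the following form. Suppose a function is holomorphic on a domain $\{\operatorname{Re}\lambda_D>\mathrm{const}\}$, is bounded by a polynomial times $\exp(\mathrm{const}\,|\operatorname{Re}\lambda|)$, and vanishes at the points of $\Lambda$ in this domain. Then it is zero. Applied to the derivatives of~\eqref{eq_poisson}, this shows that $L_qE_\lambda=q(\lambda)E_\lambda$.

\begin{proposition}\label{prop_expansion}
The functions $\gamma_w$ are well defined. If all $\operatorname{Re}\lambda_D>0$ and no $z_\beta(\lambda)$ is an integer, then on $x^{-1}(\mathcal U)$
\begin{equation}\label{eq_expansion}
E_\lambda=\sum_{w\in W}\gamma_w(\lambda)\,\Phi_{w\cdot\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
By \S\,\ref{subsec_invariant} and Lemma~\ref{lem_basis}, $E_\lambda=\sum C_w(\lambda)\Phi_{w\cdot\lambda}$ with holomorphic~$C_w$. It suffices to show that the $C_w$ satisfy~\eqref{eq_cocycle} for real $\lambda$ outside a countable union of hyperplanes.

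For such $\lambda$ and $w\ne1$, the vector $\lambda-w\cdot\lambda$ is a nonzero non-negative combination of~$S$. So $C_1$ is the limit of $(x^{-\lambda}E_\lambda)(ho)$ as $s\to0$. By~\eqref{eq_ev}, this limit is
\[
d(\lambda)\int_K\prod_D|\langle k^{-1}f_{\omega_D},f_{\omega_D}\rangle|^{2\lambda_D}\,dk .
\]
It equals $1$ on $\Lambda_+$ by Schur orthogonality, hence everywhere by Carlson's theorem.

Now fix $\sigma$ and~$w$. Choose a real cocharacter $\zeta$ with $\zeta(\sigma)=0$ and $\zeta=1$ on $S\setminus\{\sigma\}$, and put $h_t=t^\zeta$ for $0<t<1$. As $t\to0$, the functionals~\eqref{eq_ev} for $h=h_t$ tend to the evaluation at a point $o_\sigma\in Y_\sigma$. By Proposition~\ref{prop_rank_one}, there is a path in $G$ from $g_0$ to $g_1$ such that $\tilde u(go_\sigma)$ is small at $g_0$, is less than $1$ before $g_1$, and equals $1$ at~$g_1$.

Put $F_t(g)=E_\lambda(gh_to)$. By \eqref{eq_poisson} and~\eqref{eq_ev}, the $F_t$ extend holomorphically to a fixed connected neighborhood $\mathcal N$ of the path in a complexification of the real manifold~$G$, and they are $O(t^{-2\zeta(\lambda)})$ there. By~\eqref{eq_N}, on a small ball $\mathcal O\subset\mathcal N$ around $g_0$ and for small $t$,
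\[
F_t(g)=\sum_{w'\in W}C_{w'}\,t^{-2\zeta(w'\cdot\lambda)}\varphi_{w'}(g,t),
\]
where $\varphi_{w'}$ is holomorphic at $t=0$ and $\varphi_{w'}(g,0)=\Phi^\sigma_{w'\cdot\lambda}(go_\sigma)$. The stabilizer of $\zeta$ in $W$ is $\{1,s_\sigma\}$. By the choice of $\lambda$, the coefficient of $t^{l}$, $l=-2\zeta(w\cdot\lambda)$, is therefore
\[
F(g)=C_w\Phi^\sigma_{w\cdot\lambda}(go_\sigma)+C_{s_\sigma w}\Phi^\sigma_{s_\sigma w\cdot\lambda}(go_\sigma).
\]

We claim that $F$ extends holomorphically along the whole path. Given $n$, choose a polynomial $\sum_jk_jZ^j$ that equals $1$ at $Z=2^{-l}$ and vanishes at $Z=2^{-l'}$ for every other exponent $l'<l+n$ of the expansion. Put $\widetilde F_t=t^{-l}\sum_jk_jF_{2^{-j}t}$. Then $\widetilde F_t=F+O(t^n)$ on $\mathcal O$, and $\widetilde F_t=O(t^{-n_0})$ on $\mathcal N$ with $n_0$ independent of~$n$. Fix a connected neighborhood $\mathcal N'\Subset\mathcal N$ of the path. Hadamard's three circles theorem, applied along a chain of balls, gives $\varkappa\in(0,1)$ such that
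\[
\sup_{\mathcal N'}|\varphi|\le\bigl(\sup_{\mathcal O}|\varphi|\bigr)^\varkappa\bigl(\sup_{\mathcal N}|\varphi|\bigr)^{1-\varkappa}
\]
for all holomorphic~$\varphi$. Hence $\widetilde F_t-\widetilde F_{t/2}=O(t^{\varkappa n-(1-\varkappa)n_0})$ on~$\mathcal N'$. For large $n$ the sequence $\widetilde F_{2^{-i}}$ converges uniformly on $\mathcal N'$, which proves the claim.

Thus $F$ stays bounded as $g\to g_1$ along the path. Corollary~\ref{cor_bounded} gives $C_{s_\sigma w}=\gamma_\sigma(w\cdot\lambda)C_w$.
\end{proof}

\subsection{Residues}

\begin{proposition}\label{prop_residues}
For every $w$ with $w\beta=\sigma\in S$, the right-hand side of~\eqref{eq_r} is defined on the hyperplane $z_\beta=n$ and equals $\tilde r_{\beta,n}$.
\end{proposition}

\begin{proof}
For $w=1$ this is read off from the hypergeometric series in Proposition~\ref{prop_rank_one}. We reduce to that case by a symmetry of the Pieri coefficients.

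Fix $\mu\in\Lambda_+$ with $\beta^\vee(\mu)\ge n$. By triangularity,
\[
p_\mu\Phi_\lambda=\sum_{\eta\in\mu-\ZZ^+S}A_\eta(\lambda)\,\Phi_{\lambda+\eta}
\]
with rational functions $A_\eta$, and $A_\mu=1$. Put $A_\eta=0$ for all other~$\eta$. For fixed $\eta$ we have $A_\eta(\lambda)=n_{\lambda\mu}^{\lambda+\eta}$ when $\lambda\in\Lambda_+$ and all $\lambda_D$ are large. So $A_\eta=0$ unless $\eta$ is a weight of $V_\mu$, and the sum is finite. After clearing denominators, Carlson's theorem gives $p_\mu E_\lambda=\sum A_\eta(\lambda)E_{\lambda+\eta}$ for large $\operatorname{Re}\lambda_D$. Insert~\eqref{eq_expansion} and compare the coefficients of $\Phi_{w\cdot(\lambda+\eta)}$:
\begin{equation}\label{eq_symmetry}
\gamma_w(\lambda)\,A_{w\eta}(w\cdot\lambda)=A_\eta(\lambda)\,\gamma_w(\lambda+\eta).
\end{equation}

Next we show that, whenever $\beta^\vee(\eta)\ge n$,
\begin{equation}\label{eq_res_A}
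\Res_{z_\beta=n}A_{\eta-n\beta}(\lambda)=\tilde r_{\beta,n}(\lambda)\,A_\eta(\lambda-n\beta).
\end{equation}
Work over the local ring of the hyperplane $z_\beta(\lambda)=n$, and extend each $\tilde r_{\beta,j}$ to a rational function regular along its hyperplane. For $\nu\in\mu-\ZZ^+S$ or $\nu=0$ put $j=n+\beta^\vee(\nu)$, and set
\[
\Phi'_{\lambda+\nu}=
\begin{cases}
\Phi_{\lambda+\nu}&\text{if }j\le0,\\[2pt]
\Phi_{\lambda+\nu}-\dfrac{\tilde r_{\beta,j}(\lambda+\nu)}{z_\beta(\lambda)-n}\,\Phi_{\lambda+\nu-j\beta}&\text{if }j>0.
\end{cases}
\]
By Lemma~\ref{lem_poles}, these series have regular coefficients, and their leading coefficients are~$1$. So a series with regular coefficients expands in them with regular coefficients. The subtracted terms involve only exponents on which $z_\beta$ is negative. Hence in the expansion of such a series in the $\Phi_{\lambda+\nu}$, the coefficients with $j\ge0$ are regular. Applying this to $p_\mu\Phi_{\lambda-n\beta}$ and $p_\mu\Phi'_\lambda$, with $\nu=\eta-n\beta$, we obtain~\eqref{eq_res_A}. The argument applies to every positive root.

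Formula~\eqref{eq_res_A} for $(\beta,\mu)$ and for $(\sigma,w\mu)$ gives
\begin{align*}
\Res A_{\mu-n\beta}(\lambda)&=\tilde r_{\beta,n}(\lambda),\\
\Res A_{w\mu-n\sigma}(w\cdot\lambda)&=\tilde r_{\sigma,n}(w\cdot\lambda)\,A_{w\mu}(w\cdot(\lambda-n\beta)).
\end{align*}
By~\eqref{eq_symmetry},
\begin{align*}
A_{w\mu-n\sigma}(w\cdot\lambda)&=A_{\mu-n\beta}(\lambda)\,\gamma_w(\lambda+\mu-n\beta)/\gamma_w(\lambda),\\
A_{w\mu}(w\cdot(\lambda-n\beta))&=\gamma_w(\lambda+\mu-n\beta)/\gamma_w(\lambda-n\beta).
\end{align*}
Since $\beta$ is not an inversion of $w$, Lemma~\ref{lem_transversal} applied along a reduced word shows that $\gamma_w$ has no zero or pole along any hyperplane $z_\beta=\mathrm{const}$. Therefore $\tilde r_{\beta,n}(\lambda)=\tilde r_{\sigma,n}(w\cdot\lambda)\gamma_w(\lambda)/\gamma_w(\lambda-n\beta)$.
\end{proof}

\subsection{Reconstruction of the series}

\begin{proposition}\label{prop_series}
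There are formal coordinates $e^\lambda=x^\lambda\exp\bigl(\sum_{\tau\ne0}\ell'_\tau(\lambda)x^{-\tau}\bigr)$, with each $\ell'_\tau$ linear, and a power series $\Theta$ in the $u_\sigma$ with constant term $1$, such that
\[
\Phi_\lambda=\Theta\sum_{\tau\in\ZZ^+S}\psi_\tau(\lambda)\,e^{\lambda-\tau}.
\]
In particular, the $\psi_\tau$ are well defined.
\end{proposition}

\begin{proof}
Write $\Phi_\lambda=x^\lambda\exp\bigl(\sum_{\tau\ne0}\ell_\tau(\lambda)x^{-\tau}\bigr)$. Since $\Omega$ has order two, the equation $\Phi_\lambda^{-1}\Omega\Phi_\lambda=\Omega_0(\lambda)$ expresses $\delta_\tau\ell_\tau$ as a polynomial of total degree at most two in $\lambda$ and the preceding~$\ell_{\tau'}$. By induction, $\ell_\tau$ is a rational function of degree at most one whose denominator is a product of functions~$\delta_{\tau'}$. As $(\tau',\xi)>0$, the function $(\lambda,s)\mapsto s\,\ell_\tau(\lambda/s)$ is regular at $(\xi,0)$. It is homogeneous of degree one, so Taylor's and Euler's formulas give
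\[
\ell_\tau(\lambda+t\xi)=\ell'_\tau(\lambda+t\xi)+\ell''_\tau+O(1/t)\qquad(t\to\infty)
\]
with $\ell'_\tau$ linear and $\ell''_\tau$ constant. Use these $\ell'_\tau$, put $\Theta=\exp\sum\ell''_\tau x^{-\tau}$, and write $\Phi_\lambda=\Theta\sum\tilde\psi_\tau(\lambda)e^{\lambda-\tau}$.

For $\tau\ne0$ and general $\lambda$, the rational function $t\mapsto\tilde\psi_\tau(\lambda+t\xi)$ vanishes at infinity, so it is the sum of its principal parts. By Lemma~\ref{lem_poles} and Proposition~\ref{prop_residues}, $\tilde\psi_\tau$ has only simple poles, along the hyperplanes $z_\beta=n$, with residues $r_{\beta,n}(\lambda)\tilde\psi_{\tau-n\beta}(\lambda-n\beta)$. The partial fraction expansion, evaluated at $t=0$, is exactly~\eqref{eq_psi}. Thus $\tilde\psi_\tau=\psi_\tau$.
\end{proof}

Let $\lambda\in\Lambda_+$. As $t\to0^+$ we have $E_{\lambda+t\xi}\to p_\lambda$. By the choice of $\xi$, the right-hand side of~\eqref{eq_expansion} at $\lambda+t\xi$ is meromorphic in~$t$. So its polar part at $t=0$ vanishes and its constant term is~$p_\lambda$. Each Laurent coefficient is a finite sum of products of a monomial $x^{w\cdot\lambda}$, a polynomial in $\log x$ and a convergent power series in~$u$. A function determines such an expansion, so the identity holds formally, and we may pass to the coordinates~$e$.

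Denote by $b_w(t)$ the summand in~\eqref{eq_m}, and regard $L=\log e$ as an independent variable. The coefficient of $e^{\lambda-\tau}$ gives
\begin{equation}\label{eq_limit}
\sum_wb_w(t)\exp\langle tw\xi,L\rangle=m+O(t),
\end{equation}
where $m$ is the coefficient of $e^{\lambda-\tau}$ in $\Theta^{-1}p_\lambda$. Setting $L=0$, we see that the limit~\eqref{eq_m} exists and that
\begin{equation}\label{eq_character}
P_\lambda=\Theta^{-1}p_\lambda,\qquad\text{hence}\qquad p_\lambda=P_\lambda/P_0 .
\end{equation}

\begin{lemma}\label{lem_rational}
For $r\in\QQ$ let $\bar r\in(0,1]$ be congruent to $r$ modulo~$\ZZ$. Write $\gamma_w(\lambda+t\xi)$ in~\eqref{eq_m} as a product of factors $\Ga(r+r't)^{\pm1}$, and replace each $\Ga(r+r't)$ by $\Ga(r+r't)\Ga(\bar r)/\Ga(\bar r+r't)$. Then every summand lies in $\QQ(t)$, and the limit is unchanged.
\end{lemma}

\begin{proof}
Only the subgroup $W_0=\{w\mid w\cdot0\in\ZZ S\}$ contributes to~\eqref{eq_m}. For $\varepsilon\in\CC^\DD$ near $0$, the same procedure writes $\gamma_w(\lambda+\varepsilon)$ as a rational function times a product $J_w(\varepsilon)$ of factors $(\Ga(\bar r+\ell(\varepsilon))/\Ga(\bar r))^{\pm1}$, with $\ell$ linear over~$\QQ$.

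A product of this form that is a rational function equals~$1$. Indeed, on each rational line through $0$ its divisor is real and is periodic on both open half-lines, so it is zero if it is finite. Hence $J_w$ depends neither on the word for $w$ nor on $\lambda\in\ZZ^\DD$, and $J_{w'w}(\varepsilon)=J_{w'}(w\varepsilon)J_w(\varepsilon)$ on~$W_0$. It follows that $J_w(\varepsilon)=\pi(\varepsilon)/\pi(w\varepsilon)$ for the germ $\pi=(\prod_{w\in W_0}J_w)^{1/|W_0|}$ with $\pi(0)=1$.

Expanding~\eqref{eq_limit} in powers of $L$ shows that $\sum b_w(t)\pi(tw\xi)=m+O(t)$. Dividing by $\pi(t\xi)$, we get $\sum b_w(t)/J_w(t\xi)=m+O(t)$, so the limit is unchanged.

It remains to see that the constants $\Ga(\bar r)$ cancel. The group $W_0$ is the linear part of a point stabilizer in an affine Weyl group, so it is generated by the $s_\beta$ with $z_\beta(0)\in\ZZ$. It suffices to treat these. If $w\beta=\sigma\in S$, then
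\[
\gamma_{s_\beta}(\lambda)=\gamma_\sigma(w\cdot\lambda)\,\gamma_w(\lambda)/\gamma_w(s_\beta\cdot\lambda).
\]
The constants cancel in the first factor because $z_\sigma(w\cdot\lambda)\in\ZZ$, and in the quotient because $s_\beta\cdot\lambda-\lambda\in\ZZ^\DD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rule}]
Part (a) follows from Propositions~\ref{prop_expansion}--\ref{prop_series}, formula~\eqref{eq_limit} and Lemma~\ref{lem_rational}. By~\eqref{eq_character}, the identity in (b) holds with $c^\nu_{\lambda\mu}=n^\nu_{\lambda\mu}$; recall that $\Lambda_+$ maps onto~$(\ZZ^+)^\DD$. Triangularity shows that these coefficients are unique and rational. Their non-negativity and part (c) are~\eqref{eq_n}.
\end{proof}

\section{Multiplicity-free affine $G$-varieties with a prescribed weight monoid}\label{sec_classification}

Let now $\Gamma$ be an arbitrary monoid of dominant weights, with a finite generating set~$\mathrm E$.

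\begin{definition}\label{def_admissible}
A set $\Sigma$ is \textit{admissible} for $\Gamma$ if the following conditions hold.
\begin{enumerate}[label=(A\arabic*)]
\item $\Sigma$ is admissible for $\Gamma^\sat$ in the sense of \S\,\ref{subsec_normal}.
\item $c^\nu_{\lambda\mu}=0$ for all $\lambda,\mu\in\mathrm E$ and all $\nu\in\Gamma^\sat\setminus\Gamma$ with $\lambda+\mu-\nu\in\ZZ^+S$.
\end{enumerate}
Here $S$ and $c^\nu_{\lambda\mu}$ are attached to the pair $(\Gamma^\sat,\Sigma)$.
\end{definition}

Condition (A2) consists of finitely many equations. For saturated $\Gamma$ it is empty.

\begin{theorem}\label{thm_main}
The map $X\mapsto\Sigma_X$ is a bijection from the isomorphism classes of multiplicity-free affine $G$-varieties with weight monoid $\Gamma$ to the sets admissible for~$\Gamma$. In particular, admissibility does not depend on~$\mathrm E$.
\end{theorem}

\begin{proof}
For $\Sigma$ satisfying (A1), put $V_\lambda=\Bbbk[X(\Gamma^\sat,\Sigma)]_\lambda$ and $A(\Sigma)=\bigoplus_{\lambda\in\Gamma}V_\lambda$. By Theorem~\ref{thm_rule}, condition (A2) says that
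\begin{equation}\label{eq_pairs}
V_\lambda V_\mu\subset A(\Sigma)\quad\text{for all }\lambda,\mu\in\mathrm E.
\end{equation}
If $X$ has weight monoid $\Gamma$, then Corollary~\ref{cor_normalization} shows that $\Sigma_X$ satisfies (A1) and that $\Bbbk[X]=A(\Sigma_X)$. So (A2) holds, and the map is injective.

Conversely, let $\Sigma$ be admissible. We show that $V_{\lambda_1}\cdots V_{\lambda_n}\subset A(\Sigma)$ for all $\lambda_1,\dots,\lambda_n\in\mathrm E$, by induction on $\lambda=\sum\lambda_i$ in the dominance order. By Kostant's theorem on quadratic relations (used similarly in~\cite[\S\,3.3]{Br}), the kernel of the Cartan projection $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}\to V_\lambda$ is the sum of the kernels of the Cartan projections applied to two of the factors. Hence, by~\eqref{eq_pairs}, our product lies in the sum of $V_\lambda$ and of subspaces
\[
V_\nu\prod_{l\ne i,j}V_{\lambda_l},\qquad\nu\in\Gamma,\quad\nu<\lambda_i+\lambda_j .
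\]
If we write $\nu$ as a sum of elements of $\mathrm E$, then $V_\nu$ lies in the corresponding product. So the induction hypothesis applies to each of these subspaces.

Thus $A(\Sigma)$ is the subalgebra generated by the $V_\lambda$ with $\lambda\in\mathrm E$, and $X=\Spec A(\Sigma)$ is multiplicity-free with weight monoid~$\Gamma$. The normalization of $A(\Sigma)$ lies in $\Bbbk[X(\Gamma^\sat,\Sigma)]$ and has the same weight monoid, so the two algebras coincide. Corollary~\ref{cor_normalization} gives $\Sigma_X=\Sigma$.
\end{proof}

\section{Applications to moduli schemes}\label{sec_moduli}

\subsection{The reduced moduli scheme}

The scheme $\mathrm M_\Gamma$ of~\cite{AB} is affine of finite type and carries an action of the adjoint torus~$T_\ad$. Its orbits correspond to the isomorphism classes in Theorem~\ref{thm_main}. The closure of the orbit of $X$ is $\Spec\Bbbk[\Xi_X]$, and it contains the orbit of $X'$ exactly when $\Sigma_{X'}\subset\Sigma_X$. Moreover, every subset of $\Sigma_X$ has the form~$\Sigma_{X'}$. For these facts see~\cite[Proposition~3.7 and \S\,4]{ACF1}. In particular, the sets admissible for $\Gamma$ form a simplicial complex~$\mathcal S(\Gamma)$.

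\begin{theorem}\label{thm_moduli}
For every $\Gamma$, the scheme $(\mathrm M_\Gamma)_{\mathrm{red}}$ is isomorphic to the union of the coordinate subspaces $\Bbbk^\Sigma\subset\Bbbk^{\Sigma(\Gamma^\sat)}$, where $\Sigma$ runs over the sets satisfying \textup{(A1)} and \textup{(A2)}. In particular, the irreducible components of $\mathrm M_\Gamma$ correspond bijectively to the maximal such sets $\Sigma$ and have dimensions~$|\Sigma|$.
\end{theorem}

\begin{proof}
Let $C_\Sigma$ be the orbit closure attached to $\Sigma\in\mathcal S(\Gamma)$. By Corollary~\ref{cor_normalization} and Theorem~\ref{thm_root_monoid}, $\Bbbk[C_\Sigma]$ is a polynomial ring in $T_\ad$-eigenfunctions $t_\sigma$, $\sigma\in\Sigma$, where the weight of $t_\sigma$ is a positive multiple of~$\sigma$. Normalize $t_\sigma$ by fixing its restriction to the line~$C_{\{\sigma\}}$. Then $\Bbbk[(\mathrm M_\Gamma)_{\mathrm{red}}]$ embeds in $\varprojlim\Bbbk[C_\Sigma]$, which is the Stanley--Reisner ring of~$\mathcal S(\Gamma)$. Extend $t_\sigma$ from $C_{\{\sigma\}}$ to an eigenfunction on~$\mathrm M_\Gamma$. Its image is $t_\sigma$ plus a polynomial in variables whose weights have smaller height. By induction on the height, the embedding is surjective.
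\end{proof}

\subsection{Examples}

For saturated $\Gamma$, a set is admissible as soon as its subsets with at most two elements are. In general $\mathcal S(\Gamma)$ is subject to no restriction.

\begin{example}\label{ex_complex}
Let $\mathcal S$ be a simplicial complex with vertices $1,\dots,n$, and let $\mathcal F$ be its set of minimal non-faces. Put $G=\SL_2^n\times(\Bbbk^\times)^{\mathcal F}$, with simple roots $\alpha_i$ and basic characters~$\varepsilon_F$. If $\mathcal F=\varnothing$, take $\Gamma=\sum\ZZ^+\alpha_i$. Otherwise let $\Gamma'$ consist of the integral combinations
\[
\sum_ik_i\alpha_i+\sum_Fd_F\varepsilon_F\quad\text{with}\quad d_F\ge0,\quad0\le k_i\le d:=\sum_Fd_F .
\]
Here $\Sigma(\Gamma')=\{\alpha_1,\dots,\alpha_n\}$, and every subset $\{\alpha_i\mid i\in I\}$ is admissible. The corresponding algebra is the part of $\Bbbk[Q_1\times\dots\times Q_n\times(\Bbbk^\times)^{\mathcal F}]$ with highest weights in~$\Gamma'$. Here $Q_i\subset\mathfrak{sl}_2$ is the quadric $\det=1$ for $i\in I$ and $\det=0$ for $i\notin I$.

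Put $\lambda_F=\varepsilon_F+\sum_{i\in F}\alpha_i$. Remove from $\Gamma'$ the weights $2\varepsilon_F$ and all weights with $d=1$ other than the~$\lambda_F$. This leaves a monoid $\Gamma$ with saturation~$\Gamma'$. A removed weight can occur in a product only as $2\varepsilon_F$ in the square of the module of highest weight~$\lambda_F$. It does occur there exactly when $F\subset I$. Hence $\mathcal S(\Gamma)\simeq\mathcal S$, and every union of coordinate subspaces is isomorphic to some $(\mathrm M_\Gamma)_{\mathrm{red}}$.
\end{example}

\begin{example}\label{ex_pell}
Let $G=\SL_2\times(\Bbbk^\times)^2$, with fundamental weight $\varpi$, simple root $\alpha$ and basic characters $\varepsilon_1,\varepsilon_2$. For integers $2\le a\le b$ put $\lambda=(a+b)\varpi+\varepsilon_1$, $\mu=4\varpi+\varepsilon_2$, and
\[
\Gamma'=\{i\lambda+j\mu-k\alpha\mid i,j,k\in\ZZ^+,\ k\le ai+2j\}.
\]
Then $\Sigma(\Gamma')=\{\alpha\}$, with $\varrho^+_\alpha=ai+2j-k$ and $\varrho_\alpha^-=bi+2j-k$. Remove from $\Gamma'$ the weight $\nu=\lambda+\mu-2\alpha$ and the weights $\lambda-k\alpha$, $\mu-k\alpha$ with $k\ge1$. This leaves a monoid $\Gamma$ with saturation $\Gamma'$, and $\{\alpha\}$ is admissible for $\Gamma$ exactly when $c^\nu_{\lambda\mu}=0$.

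Let $x,y$ be the two $U$-invariant matrix entries on~$\SL_2$. The algebra of $X(\Gamma',\{\alpha\})$ is the subalgebra of $\Bbbk[G]$ whose highest weight vectors are the monomials $x^{\varrho^+_\alpha}y^{\varrho^-_\alpha}$ times the appropriate characters. By the Clebsch--Gordan decomposition, $c^\nu_{\lambda\mu}=0$ if and only if the second transvectant of $x^ay^b$ and $x^2y^2$ vanishes. This transvectant is a nonzero multiple of $(a^2-4ab+b^2-a-b)x^ay^b$. Thus $(\mathrm M_\Gamma)_{\mathrm{red}}$ is a line if
\[
(a+b+1)^2-3(a-b)^2=1,
\]
for instance if $(a,b)=(5,20),(20,76),(76,285)$, and it is a point otherwise. The solutions form an infinite set with no three points on a line. So condition (A2) cannot be replaced by finitely many linear inequalities and congruences in $(a,b)$.
\end{example}

\end{document}
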